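\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{assum}[theo]{Assumptions}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The Imry--Ma phenomenon for the $\varphi^4_2$ field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Euclidean $\vp^4$ field on the plane in an external field given by a quenched white noise. We prove that arbitrarily weak noise removes the phase transition. For every coupling constant, mass and mean field there is almost surely exactly one Gibbs measure, and the influence of arbitrary boundary conditions decays at least polynomially in total variation. The decay is exponential when the mean field lies outside a closed null set, which is empty for strong noise. The proof rests on a surface tension estimate that is uniform in the ultraviolet cutoff and in the external field. We derive it from a correlation inequality and an a priori bound for a stochastic reaction-diffusion equation.
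\end{abstract}

\maketitle

\section{Introduction}

We consider a real scalar field $\vp$ on the plane whose law is formally proportional to
\begin{equation}\label{eq:model}
\exp\Big(-\int_{\R^2}\Big[\frac12|\nabla\vp|^2+\frac12\vp^2+\frac\lambda4\wick{\vp^4}+\frac\mu2\wick{\vp^2}-(h+\kappa\xi)\vp\Big]dx\Big)\,d\vp .
\end{equation}
Here $\lambda,\kappa>0$ and $\mu,h\in\R$, the colons denote Wick ordering, and $\xi$ is a white noise on $\R^2$ which is sampled once and then kept fixed. The Gibbs measures of \eqref{eq:model} are introduced in Definition \ref{def:gibbs}. If $\kappa=h=0$ and $\mu$ is sufficiently negative, there is more than one \cite{GJS}. Imry and Ma \cite{IM} argued that in two dimensions any random field destroys such coexistence. The field theoretic literature on random fields, for example \cite{PS}, starts from the action in \eqref{eq:model}. We prove the Imry--Ma prediction for this continuum model.

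On a lattice the prediction is well understood. It was proved for a large class of spin systems by Aizenman and Wehr \cite{AW}, and quantitative versions with doubly logarithmic rates are given in \cite{Ch,DHP}. Aizenman and Peled \cite{AP} obtained a power law for Ising ferromagnets of finite range. For the nearest neighbour Ising model, exponential decay is proved in \cite{DX,AHP}. In the continuum, \cite{DO} treats minimizers of a double well functional with a bounded random field, so that no renormalization is needed, and \cite{BS} constructs a random field version of the critical Ising field in bounded domains. Uniqueness results for $\vp^4_2$, such as the one in \cite{BDW} for the dynamics, concern parameters at which the model without disorder already has a single phase. To our knowledge, uniqueness for \eqref{eq:model} at low temperature has not been proved before.

All the lattice proofs compare the fluctuations of the random field in a square with the cost of cutting the bonds around it. At mesh $\ve$ there are $\ve^{-1}$ such bonds per unit length and the spins are unbounded, so the estimates degenerate as $\ve\to0$. Moreover, the argument of \cite{AP} needs a bound on this cost which is \emph{linear} in the boundary influence. Estimates whose constants depend on the local size of $\xi$ do not give this. We use the inequality of Ding, Song and Sun \cite{DSS} to remove the external field and the common part of two boundary conditions. The same inequality was used in \cite{BD} to prove log-Sobolev inequalities uniformly in the cutoff. What remains is to bound the flux of the magnetization through a Dirichlet boundary, in a model without disorder. For this we write the field as a stationary solution of a stochastic reaction-diffusion equation, subtract the stochastic convolution as in \cite{DPD}, and use the cubic damping as in \cite{MW,MoW,GH}.

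Our main results are Theorems \ref{theo:main} and \ref{theo:mainexp}. The first gives, for all parameters, almost sure existence and uniqueness of the Gibbs measure, with a power law for the influence of boundary conditions. No growth condition is imposed on the latter. The second gives exponential decay for all $h$ outside a closed null set, and for all $h$ if $\kappa$ is large. We expect exponential decay always, but we do not prove it for weak disorder at $h=0$.

Section \ref{sec:lattice} introduces the lattice approximation and states the a priori estimate, whose proof is in Appendix \ref{app}. In Section \ref{sec:abstract} we prove two decay theorems for ferromagnets on a fine lattice, under assumptions that involve only the unit scale. In Section \ref{sec:cont} we verify these assumptions and pass to the continuum.

\section{The $\vp^4$ field on a lattice}\label{sec:lattice}

\subsection{The finite volume measures}

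The mesh $\ve$ is a small negative power of $2$. On $\ve\Z^2$ we write
\[
\int_Df=\ve^2\sum_{x\in D}f_x,\qquad (\Delta f)_x=\ve^{-2}\sum_{y\sim x}(f_y-f_x),
\]
and $\partial D$ is the set of sites outside $D$ with a neighbour in $D$. The lengths $r,\ell,L$ are positive integers. Put $\Lambda_r=(-r,r)^2$ and $Q_r=\Lambda_r\cap\ve\Z^2$. Each $x\in\partial Q_r$ has exactly one neighbour in $Q_r$, denoted by $x'$.

Let $G=(1-\Delta)^{-1}\ve^{-2}\one_{\{0\}}$ be the covariance of the lattice free field. It satisfies the standard bound
\begin{equation}\label{eq:green}
0\le G(x)\le C\log\Big(2+\frac1{|x|+\ve}\Big).
\end{equation}
Set $c_\ve=G(0)$ and
\begin{equation}\label{eq:U}
U(a)=\frac\lambda4a^4+\frac12(1+\mu-3\lambda c_\ve)a^2 .
\end{equation}
Given a finite set $D$, a boundary condition $\eta\in\R^{\partial D}$ and a field $g\in\R^D$, let $\pi_D^{\eta,g}$ be the probability measure on $\R^D$ with density proportional to
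\begin{equation}\label{eq:weight}
\exp\Big(-\frac12\sum_{\{x,y\}}(\vp_x-\vp_y)^2-\int_D\big(U(\vp)-g\vp\big)\Big),\qquad \vp=\eta\text{ on }\partial D .
\end{equation}
The sum is over the edges that meet $D$.

To have extremal boundary conditions, we truncate the spins at height
\[
R=\ve^{-2}.
\]
For $|\eta|\le R$ let $Z_D^{\eta,g}$ be the integral of \eqref{eq:weight} over $[-R,R]^D$, and let $\av{\cdot}_D^{\eta,g}$ be the corresponding expectation. The boundary conditions $\eta\equiv\pm R$ are denoted by $\pm$.

\subsection{Correlation inequalities and truncation}

Both families of measures have the Markov property. By the FKG inequality they are stochastically increasing in $\eta$ and $g$. In particular,
\begin{equation}\label{eq:mono}
\av{\vp_x}_D^{-,g}\le\av{\vp_x}_{D'}^{\eta,g}\le\av{\vp_x}_D^{+,g}\qquad\text{for }x\in D\subset D'.
\end{equation}

\begin{lemma}\label{lem:dss}
For arbitrary $\eta,g$ and for $\theta\ge0$, $k\ge0$ we have
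\[
\pi_D^{\eta+\theta,g+k}(\vp_x)-\pi_D^{\eta-\theta,g-k}(\vp_x)\le2\,\pi_D^{\theta,k}(\vp_x).
\]
\end{lemma}

\begin{proof}
By \cite[Thm.~1.1]{DSS}, a ferromagnetic Ising model on a finite graph satisfies
\[
\av{\sigma_o}_{g+k}-\av{\sigma_o}_{g-k}\le\av{\sigma_o}_k-\av{\sigma_o}_{-k}
\]
for all external fields $g$ and all $k\ge0$. Boundary values act in \eqref{eq:weight} as external fields on the adjacent sites. By \cite{SG}, the measures $\pi_D^{\eta,g}$ are limits, with convergence of moments, of ferromagnetic Ising models in which each $\vp_x$ is a positive multiple of a block sum of spins. We sum the inequality over a block and pass to the limit.
\end{proof}

In the rest of this section, constants and the required smallness of $\ve$ depend only on $\lambda$ and $\mu$.

\begin{lemma}\label{lem:trunc}
Let $D\subset Q_{1/\ve}$, $|\eta|\le R$ and $|g|\le R$. Then, for $x\in D$,
\[
\pi_D^{\eta,g}(\vp_x^2)\le R^2,\qquad \big|\pi_D^{\eta,g}(\vp_x)-\av{\vp_x}_D^{\eta,g}\big|\le\ve^2 .
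\]
\end{lemma}

\begin{proof}
Write $\pi=\pi_D^{\eta,g}$ and $a=\max_{x\in D}\|\vp_x\|_{L^{24}(\pi)}$. We integrate by parts against $\vp_x^{21}$ at a maximizing site. Since $4+\ve^2(1+\mu-3\lambda c_\ve)\ge0$, H\"older's inequality gives
\[
\lambda\ve^2a^{24}\le21a^{20}+a^{21}(4a+4R+1).
\]
Hence $a\le C\ve^{-4/3}\le R$, and
\[
p:=\pi\big(\max_D|\vp|>R\big)\le4\ve^{-4}(a/R)^{24}\le C\ve^{12}.
\]
The two means differ by at most $Rp+a\sqrt p\le\ve^2$.
\end{proof}

\subsection{An a priori estimate without disorder}

The next result says that the boundary value $R$ has a bounded effect at unit distance. The sum in it is the flux through a unit piece of the Dirichlet boundary and has order $\ve^{-1}$ terms.

\begin{prop}\label{prop:apriori}
Let $D\subset Q=Q_r\subset Q_{1/\ve}$. Let $\theta=R$ on $\partial D\cap Q$ and $\theta=0$ on $\partial D\setminus Q$, and put $u_x=\pi_D^{\theta,1}(\vp_x)\ge0$. If $z\in\Z^2$ and $(z+Q_2)\cap Q\subset D$, then
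\[
\int_{(z+Q_1)\cap Q}u\;+\sum_{x\in\partial Q:\ x'\in z+Q_1}u_{x'}\le C .
\]
\end{prop}

\begin{proof}
See Appendix \ref{app}.
\end{proof}

\section{Abstract results for a ferromagnet in a random field}\label{sec:abstract}

In this section $U$ is any continuous function, possibly depending on $\ve$, and only the truncated measures are used. We call $C_r=Q_{r+2}\setminus Q_r$ a collar. A boundary condition for $C_r$ is written $(\eta,\sigma)$, with $\eta$ on $\partial Q_{r+2}$ and $\sigma$ in $Q_r$.

\begin{assum}\label{as}
There is a constant $B\ge1$, independent of $\ve$, with the following properties.
\begin{enumerate}
\item For $|g|\le R-1$,
\[
\int_{Q_1}\big(\av{\vp}_{Q_2}^{+,g+1}-\av{\vp}_{Q_2}^{-,g-1}\big)\le B .
\]
\item For each $r\le\ve^{-1}-2$ there are numbers $K_x\ge0$, $x\in\partial Q_{r+2}$, with $\sum_xK_x\le Br$, such that for all $|\eta|\le R$ and $|g|\le R-1$,
\[
\av{\vp_{x'}}_{C_r}^{(\eta,+),g+1}-\av{\vp_{x'}}_{C_r}^{(\eta,-),g-1}\le K_x .
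\]
\end{enumerate}
\end{assum}

From now on $g$ is the random field
\begin{equation}\label{eq:g}
g_x=h+\kappa\ve^{-2}\xi\big(\one_{x+[0,\ve)^2}\big).
\end{equation}
We drop it from the notation when possible, and $\Prob,\E$ refer to $\xi$.

Throughout the section Assumptions \ref{as} hold, $\ve$ is small in terms of $B,\kappa,h$, and all lengths are at most a fixed multiple of $\ve^{-1/2}$. The event $\Omega_0=\{|g|\le R-1\text{ on }Q_{1/\ve}\}$ fails with probability smaller than any power of $\ve$. Outside $\Omega_0$ the inequality in (2) still holds with $2R$ in place of $K_x$, and the random variables to which we apply the assumptions are bounded by powers of $\ve^{-1}$. Thus $\Omega_0^c$ contributes at most $\ve$ to each expectation. Constants do not depend on $\ve$ or $h$.

Let $\|\nu-\nu'\|_D$ be the supremum of $|\nu(F)-\nu'(F)|$ over functions $0\le F\le1$ of the field in $D$. We define
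\[
w_D^g(x)=\av{\vp_x}_D^{+,g}-\av{\vp_x}_D^{-,g},\qquad
m(\ell)=m_h(\ell)=\E\, w_{Q_\ell}(0),
\]
\[
\delta_{r,L}=\sup_\eta\big\|\av{\cdot}_{Q_L}^+-\av{\cdot}_{Q_L}^\eta\big\|_{Q_r}.
\]
By \eqref{eq:mono}, $w_D(x)$ is nonnegative and decreases as $D$ grows. For $z\in\Z^2$ put
\[
W_z^\ell=\ve^2\sum_{x\in z+[0,1)^2}w_{x+Q_\ell}(x).
\]
This variable has mean $m(\ell)$, decreases in $\ell$, and depends only on $g$ in $z+(-\ell,\ell+1)^2$. Each $x$ in the sum satisfies $z+Q_2\subset x+Q_3$. So for $\ell\ge3$, Assumption (1) gives $W_z^\ell\le B$ on $\Omega_0$, and by translation invariance
\begin{equation}\label{eq:start}
\E(W_z^\ell)^2\le2B^2,\qquad m(\ell)\le\E\big[\av{\vp_0}_{Q_3}^{+,g+1}-\av{\vp_0}_{Q_3}^{-,g-1}\big]\le2B .
\end{equation}

\begin{lemma}\label{lem:tv}
Fix $L$ and $\eta$, and put
\[
q_r=\big\|\av{\cdot}_{Q_L}^+-\av{\cdot}_{Q_L}^\eta\big\|_{Q_r},\qquad t_r=\sum_{x\in\partial Q_{r+2}}K_xw_{Q_L}(x).
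\]
On $\Omega_0$, for $r+3\le L$,
\[
q_r\le q_{r+3}\big(1-e^{-t_r/q_{r+3}}\big)\le t_r ,
\]
where the middle term is zero if $q_{r+3}=0$.
\end{lemma}

\begin{proof}
Let $\theta\ge\theta'$ be boundary conditions for $Q_{r+2}$, and put $M=\sum_xK_x(\theta_x-\theta_x')$. The logarithm of the relative density of their marginals on $Q_r$ is, up to a constant,
\[
\sigma\mapsto\log Z_{C_r}^{(\theta,\sigma)}-\log Z_{C_r}^{(\theta',\sigma)}.
\]
We have $\partial_{\theta_x}\log Z_{C_r}^{(\theta,\sigma)}=\av{\vp_{x'}}_{C_r}^{(\theta,\sigma)}-\theta_x$. By Assumption (2) the displayed function therefore has oscillation at most $M$. The relative density is then at least $e^{-M}$, and the marginals are at distance at most $1-e^{-M}$.

Let $\nu$ and $\nu'$ be the laws of the spins on $\partial Q_{r+2}$ under $\av{\cdot}_{Q_L}^+$ and $\av{\cdot}_{Q_L}^\eta$. They are stochastically ordered, and they remain so after $\nu\wedge\nu'$ is subtracted from both. Strassen's theorem thus gives a coupling with $\theta\ge\theta'$ in which $\theta\ne\theta'$ has probability $q\le q_{r+3}$. In this coupling $M$ has mean at most $t_r$. Jensen's inequality yields $q_r\le q(1-e^{-t_r/q})$, and the right side increases in $q$.
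\end{proof}

\begin{lemma}\label{lem:resp}
Let $r+3\le L$, and let $k\ge0$ be a function on $Q_L$ with $k\le1$ on $C_r$. On $\Omega_0$,
\[
\int_{-1}^1\Big(\int_{Q_{r+2}}k\,w_{Q_L}^{g+sk}\Big)ds\le\sum_{x\in\partial Q_{r+2}}K_x\big(\av{\vp_x}_{Q_L}^{+,g+k}-\av{\vp_x}_{Q_L}^{-,g-k}\big).
\]
\end{lemma}

\begin{proof}
Let $k_1=k\one_{Q_{r+2}}$, $k_2=k-k_1$ and $Z^\pm(s)=Z_{Q_L}^{\pm,\,g+sk_1\pm k_2}$. By monotonicity in the field, the inner integral is at most $\frac{d}{ds}\log(Z^+(s)/Z^-(s))$. For $\theta$ on $\partial Q_{r+2}$ put
\[
\Phi(\theta)=\log Z_{Q_{r+2}}^{\theta,g+k}-\log Z_{Q_{r+2}}^{\theta,g-k}.
\]
The Markov property gives
\[
\frac{Z^+(-1)}{Z^+(1)}=\av{e^{-\Phi}}_{Q_L}^{+,g+k},\qquad \frac{Z^-(1)}{Z^-(-1)}=\av{e^{\Phi}}_{Q_L}^{-,g-k}.
\]
By Jensen's inequality, the left side of the claim is at most $\av{\Phi}_{Q_L}^{+,g+k}-\av{\Phi}_{Q_L}^{-,g-k}$. Conditioning on the spins in $Q_r$ and using Assumption (2), we find
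\[
\partial_{\theta_x}\Phi=\av{\vp_{x'}}_{Q_{r+2}}^{\theta,g+k}-\av{\vp_{x'}}_{Q_{r+2}}^{\theta,g-k}\le K_x .
\]
Hence $\sum_xK_x\theta_x-\Phi(\theta)$ is increasing, and the claim follows by stochastic domination.
\end{proof}

We now introduce the surface tension of \cite{AP}. For $\ell\ge3$ let $S=[-\ell,\ell)^2\cap\ve\Z^2$ and
\[
\mathcal D(s)=\int_Sw_{Q_{3\ell}}^{g+s\one_S},\qquad \tau_\ell=\int_\R\mathcal D(s)\,ds .
\]
The function $\mathcal D$ is the derivative of $\log\big(Z_{Q_{3\ell}}^{+,g+s\one_S}/Z_{Q_{3\ell}}^{-,g+s\one_S}\big)$. As $s\to\pm\infty$ the spins in $S$ tend to $\pm R$. Therefore
\begin{equation}\label{eq:tau}
e^{-\tau_\ell}=\frac{Z^{+-}Z^{-+}}{Z^{++}Z^{--}},
\end{equation}
where the partition functions are those of the annulus $Q_{3\ell}\setminus S$, with the indicated outer and inner boundary conditions. In particular, $\tau_\ell$ depends only on the field in the annulus.

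\begin{cor}\label{cor:three}
For $\ell\ge3$, and with $C$ depending only on $B$,
\begin{align}
\E\tau_\ell&\le2B\ell\,m(\ell)+\ve,\label{eq:tension}\\
\int_{-1}^1m_{h+s}(\ell)\,ds&\le C/\ell,\label{eq:average}\\
m(12)&\le C/\kappa.\label{eq:strong}
\end{align}
\end{cor}

\begin{proof}
Apply Lemma \ref{lem:resp} with $r=2\ell-2$, $L=3\ell$ and $k=t\one_S$, and let $t\to\infty$. For $x\in\partial Q_{2\ell}$ the square $x+Q_\ell$ lies in $Q_{3\ell}\setminus S$. By \eqref{eq:mono} we get $\tau_\ell\le\sum_xK_xw_{x+Q_\ell}(x)$ on $\Omega_0$. This proves \eqref{eq:tension}.

Next take $k\equiv1$ and $L=r+5$. For $x\in Q_{r+2}$ we have $Q_L\subset x+Q_{2r+7}$, and for $x\in\partial Q_{r+2}$ we have $x+Q_3\subset Q_L$. Taking expectations and using \eqref{eq:start},
\[
r^2\int_{-1}^1m_{h+s}(2r+7)\,ds\le2B^2r+\ve .
\]
Since $m$ is decreasing and bounded, \eqref{eq:average} follows.

Finally, write $g=\hat g+N\one_S$, where $N$ is the average of $g$ over $S$. The variable $N$ is Gaussian, independent of $\hat g$, and has density at most $\ell/\kappa$. Since $Q_{3\ell}\subset x+Q_{4\ell}$ for $x\in S$,
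\[
4\ell^2m(4\ell)\le\E\mathcal D(0)\le\frac\ell\kappa\,\E\tau_\ell .
\]
For $\ell=3$ this gives \eqref{eq:strong}.
\end{proof}

The proof of the next theorem follows the strategy of \cite{AP}. Slow decay of $m$ would force $\mathcal D(0)$ to concentrate, and \eqref{eq:tension} prevents this.

\begin{theo}\label{theo:power}
There are $\gamma>0$ and $C$, depending only on $B$ and $\kappa$, such that
\[
m(\ell)\le C\ell^{-\gamma},\qquad \E\delta_{r,L}\le Cr(L-r)^{-\gamma}+\ve
\]
for $3\le\ell\le\ve^{-1/2}$ and $r+5\le L\le\ve^{-1/2}$.
\end{theo}

\begin{proof}
Lemma \ref{lem:tv} and \eqref{eq:mono} give $\E\delta_{r,L}\le Br\,m(L-r-2)+\ve$. So it suffices to prove the first bound.

Let $\beta\in(0,\frac18)$ and $\gamma\in(0,\frac12)$ be chosen later. Let $L$ maximize $j^\gamma m(j)$ over $3\le j\le\ve^{-1/2}$, and let $M$ be the maximum. Then
\begin{equation}\label{eq:slow}
m(j)\le(L/j)^\gamma m(L)\quad(3\le j\le L),\qquad Lm(L)\ge M,\qquad L\ge M/(2B).
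\end{equation}
We suppose that $M$ is large in terms of $B,\kappa,\beta$ and derive a contradiction. Put $\ell=\lfloor L/4\rfloor$ and $a=\lceil\beta L\rceil$, so that $3\le a\le\ell$, and define
\[
X(s)=\frac{\mathcal D(s)}{4\ell^2m(L)},\qquad Y=\frac1{4\ell^2m(L)}\sum_{z\in S\cap\Z^2}W_z^a .
\]

By \eqref{eq:slow}, $m(\ell)\le3m(L)$. Hence \eqref{eq:tension} gives $\int_\R\E X(s)\,ds\le2B/\ell$. There is thus an $s$ with $|s|\le4B/\ell$ and $\E X(s)\le\frac14$, and for it $\Prob(X(s)\le\frac12)\ge\frac12$. Adding $s\one_S$ to $g$ amounts to shifting $\xi$ by a function of squared $L^2$ norm $4\ell^2s^2/\kappa^2$. The Cameron--Martin formula and the Cauchy--Schwarz inequality yield
\begin{equation}\label{eq:anti}
\Prob\big(X(0)\le\tfrac12\big)\ge p:=\tfrac14e^{-64B^2/\kappa^2}.
\end{equation}

On the other hand, $x+Q_a\subset Q_{3\ell}\subset x+Q_L$ for $x\in S$. Therefore
\[
X(0)\le Y,\qquad 1\le\E X(0)\le\E Y\le\beta^{-\gamma}.
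\]
To estimate $\Var Y$, let $k=|z-z'|_\infty$. If $k>2a$, then $W_z^a$ and $W_{z'}^a$ are independent. If $7\le k\le2a$, put $j=\lfloor(k-1)/2\rfloor$, so that $\max(3,k/3)\le j\le a$. Then $W_z^j$ and $W_{z'}^j$ are independent, and
\[
\E[W_z^aW_{z'}^a]\le m(j)^2\le(3L/k)\,m(L)^2 .
\]
For $k\le6$ we use \eqref{eq:start}. There are $8k$ points at distance $k\ge1$ from $z$, so
\[
\Var Y\le\frac{338B^2+48aL\,m(L)^2}{4\ell^2m(L)^2}\le C_0\big(B^2M^{-2}+\beta\big)
\]
with an absolute constant $C_0$. By the inequalities of Chebyshev and Markov,
\begin{align*}
\Prob\big(X(0)\le\tfrac12\big)&\le\Prob\big(Y\le\tfrac34\big)+\Prob\big(Y-X(0)\ge\tfrac14\big)\\
&\le16C_0\big(B^2M^{-2}+\beta\big)+4\big(\beta^{-\gamma}-1\big).
\end{align*}
Choose $\beta$ with $16C_0\beta\le p/4$, and then $\gamma$ with $4(\beta^{-\gamma}-1)\le p/4$. For large $M$ this contradicts \eqref{eq:anti}. Hence $M$ is bounded in terms of $B$ and $\kappa$.
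\end{proof}

Our second abstract result is a finite size criterion. It allows $\ell m(\ell)$ to grow slowly, which is what will let us combine it with \eqref{eq:average}.

\begin{theo}\label{theo:exp}
There is $c_*>0$, depending only on $B$, with the following property. If $\ell m(\ell)\le c_*\sqrt{\log\ell}$ for some $6\le\ell\le\ve^{-1/2}$, then
\[
\E\delta_{1,L}\le3\cdot2^{-L/(8\ell)}\qquad\text{for all }L\le\ve^{-1/2}.
\]
\end{theo}

\begin{proof}
\emph{Step 1: the surface tension at scale $4\ell$ is small.} We work on $\Omega_0$ and use Lemma \ref{lem:tv} in $Q_{4\ell}$ with $\eta\equiv-R$. Let $n=\lfloor\ell/3\rfloor$ and $r_i=2\ell-2+3i$, and put
\[
q=q_{r_0},\qquad \bar t=\frac1n\sum_{i=0}^{n-1}\ \sum_{x\in\partial Q_{r_i+2}}K_xw_{x+Q_\ell}(x).
\]
The squares $x+Q_\ell$ that occur lie in $Q_{4\ell}\setminus Q_\ell$. Hence $\bar t$ dominates the average of the $t_{r_i}$ and is independent of $w_{Q_\ell}(0)$. Also $\E\bar t\le3B\ell m(\ell)$.

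The numbers $q_r$ increase with $r$. If $q>0$, Lemma \ref{lem:tv} and convexity give
\[
1\ge\sum_{i=0}^{n-1}(q_{r_{i+1}}-q_{r_i})\ge q\sum_{i=0}^{n-1}e^{-t_{r_i}/q}\ge qn\,e^{-\bar t/q}.
\]
Thus $\bar t\ge q\log(qn)$, and so $q\le n^{-1/2}+2\bar t/\log n$. The function $\theta\mapsto\av{\vp_0}_{Q_\ell}^\theta$ has oscillation $w_{Q_\ell}(0)$, and $\partial Q_\ell\subset Q_{r_0}$. Consequently $w_{Q_{4\ell}}(0)\le q\,w_{Q_\ell}(0)$, and
\[
m(4\ell)\le m(\ell)\Big(n^{-1/2}+\frac{6B\ell m(\ell)}{\log n}\Big)+\ve .
\]
By the hypothesis and \eqref{eq:tension}, $\E\tau_{4\ell}\le C(c_*+c_*^2+\sqrt\ve)$, with $C$ depending only on $B$. We fix $c_*$ so small that
\begin{equation}\label{eq:smalltau}
\E\tau_b\le8^{-16},\qquad\text{where }b=4\ell .
\end{equation}

\emph{Step 2: cluster swapping.} We use a construction of the type in \cite{Sh,AHP}. In a set $D$ take independent fields $\vp^1,\vp^2$ with the same $g$ and with boundary conditions $\eta^1,\eta^2$. Write $s=\vp^1+\vp^2$ and $t=\vp^1-\vp^2$. An edge $\{x,y\}$ that meets $D$ is called open if $t_xt_y>e_{xy}$, where the $e_{xy}$ are independent exponential variables of mean one.

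Apart from single site factors that are symmetric in the two fields, an edge contributes to the joint weight the factor
\[
e^{(s_xs_y-|t_xt_y|)/2}\ \text{ if closed},\qquad
2e^{s_xs_y/2}\sinh\big(|t_xt_y|/2\big)\one_{\{t_xt_y>0\}}\ \text{ if open}.
\]
So the weight is unchanged when $\vp^1$ and $\vp^2$ are exchanged on a union of open clusters. This has two consequences.

First let $D=Q_L$, $\eta^1\equiv R$ and $\eta^2=\eta$. If no cluster meeting $Q_1$ reaches $\partial Q_L$, we may exchange the fields on all these clusters. Hence
\begin{equation}\label{eq:connect}
\big\|\av{\cdot}_{Q_L}^+-\av{\cdot}_{Q_L}^\eta\big\|_{Q_1}\le\mathrm P(\text{an open path joins }Q_1\text{ to }\partial Q_L),
\end{equation}
where $\mathrm P$ is the joint law for fixed $g$. Since $t\ge0$ on $\partial Q_L$, we have $t>0$ along such a path.

Second, let $D$ be the annulus defining $\tau_b$, with $\eta^1\equiv R$ and $\eta^2\equiv-R$. Consider the configurations with no open crossing of the annulus. Exchanging the fields on the clusters of the inner boundary maps them bijectively onto all configurations with boundary conditions $+-$ and $-+$, in which a crossing is impossible. By \eqref{eq:tau}, the crossing probability equals $1-e^{-\tau_b}\le\tau_b$. The existence of an open crossing with $t>0$ is increasing in $\vp^1$ and decreasing in $\vp^2$. Its probability is therefore at most $\tau_b$ for all boundary conditions.

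\emph{Step 3: a Peierls argument.} Tile the plane by the blocks $2bz+[-b,b)^2$, $z\in\Z^2$, and surround each by the corresponding translate of the annulus. Let $k=\lfloor(L-b)/(2b)\rfloor$. We may assume $k\ge1$, as the claim is trivial otherwise.

A path as in \eqref{eq:connect} visits a self-avoiding chain of $k$ adjacent blocks starting at $z=0$. Their annuli lie in $Q_L$, and the path crosses each of them. There are at most $4^k$ chains. In each chain at least $k/16$ indices are congruent modulo $4\Z^2$, and the corresponding annuli, together with their boundaries, are disjoint.

Given the spins outside these annuli, the crossings are independent. Their probabilities are bounded by independent copies of $\tau_b$, which do not depend on $\eta$. By \eqref{eq:smalltau},
\[
\E\delta_{1,L}\le4^k(\E\tau_b)^{k/16}\le2^{-k}\le3\cdot2^{-L/(8\ell)}.\qedhere
\]
\end{proof}

\section{The continuum field in a white noise}\label{sec:cont}

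\subsection{Preparatory results}

We return to the potential \eqref{eq:U}.

\begin{lemma}\label{lem:verify}
Assumptions \ref{as} hold with a constant $B$ that depends only on $\lambda$ and $\mu$.
\end{lemma}

\begin{proof}
For (1), let $u$ be as in Proposition \ref{prop:apriori} with $Q=Q_3$ and $D=Q_2$. By Lemmas \ref{lem:dss} and \ref{lem:trunc} the integrand is at most $2u+2\ve^2$. We apply the proposition with $z=0$.

For (2), take $Q=Q_{r+2}$ and $D=C_r$. We use Lemma \ref{lem:dss} with the boundary condition $(\eta,0)$ and with $\theta=(0,R)$. Together with Lemma \ref{lem:trunc}, it gives the required inequality with $K_x=2u_{x'}+2\ve^2$. The sites $x'$ are covered by the $8(r+2)$ squares $z+Q_1$ with $z\in\Z^2$ and $|z|_\infty=r+2$. Proposition \ref{prop:apriori} applies to each of them. Hence $\sum_xK_x\le Cr$.
\end{proof}

White noise does not belong to $H^{-1}_{\rm loc}(\R^2)$, so the linear term in \eqref{eq:model} must be included in the Gaussian reference measure. With the continuum Laplacian, let
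\[
\zeta=h+\kappa(1-\Delta)^{-1}\xi .
\]
This is a stationary Gaussian field with continuous paths. For fixed $\zeta$, let $\mathcal G_\zeta$ be the law on $\mathcal D'(\R^2)$ of $\vp=\psi+\zeta$, where $\psi$ is the free field with covariance $(1-\Delta)^{-1}$. Put
\[
\wick{\vp^n}=\sum_{k=0}^n\binom nk\zeta^{n-k}\wick{\psi^k},\qquad
V_L=\int_{\Lambda_L}\Big(\frac\lambda4\wick{\vp^4}+\frac\mu2\wick{\vp^2}\Big)dx .
\]
For an open set $O$, let $\mathcal F_O$ be the $\sigma$-algebra generated by $\vp(f)$, $f\in C_c^\infty(O)$. Measurability of densities is understood up to $\mathcal G_\zeta$-null sets.

\begin{defi}\label{def:gibbs}
Let $\mathcal M_L$ be the set of probability measures of the form $e^{-V_L}\Psi\,d\mathcal G_\zeta$, where $\Psi\ge0$ is $\mathcal F_{\R^2\setminus\overline{\Lambda_L}}$-measurable. A probability measure on $\mathcal D'(\R^2)$ is a \emph{Gibbs measure} of \eqref{eq:model} if, for every $L$, it agrees on $\mathcal F_{\Lambda_L}$ with an element of $\mathcal M_L$. We put
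\[
d_{r,L}=\sup\big\{\|\nu-\nu'\|_{\Lambda_r}:\ \nu,\nu'\in\mathcal M_L\big\}.
\]
\end{defi}

This is a form of the Dobrushin--Lanford--Ruelle condition of \cite{GRS}, with $\Psi$ playing the role of an arbitrary boundary condition. The interaction outside $\overline{\Lambda_L}$ can be absorbed in $\Psi$. Hence $\mathcal M_{L+1}\subset\mathcal M_L$, and $d_{r,L}$ decreases in $L$. From now on a superscript $\ve$ marks the lattice quantities.

\begin{prop}\label{prop:limit}
For $r<L$, the quantity $d_{r,L}$ is measurable, and almost surely
\[
d_{r,L}\le2\liminf_{\ve\to0}\delta^\ve_{r,L}.
\]
\end{prop}

\begin{proof}
Let $\zeta^\ve=(1-\Delta)^{-1}g$ on the lattice, with $g$ from \eqref{eq:g}. We claim that $\E|\zeta^\ve_x-\zeta(x)|^2\le C\ve$. Indeed, at frequencies $|p|\le\ve^{-1/2}$ the Fourier transforms of the two kernels acting on $\xi$ differ by at most $C\ve/(1+|p|)$. At the remaining frequencies each has squared $L^2$ norm at most $C\ve$. By Gaussian tails and the Borel--Cantelli lemma, $\zeta^\ve\to\zeta$ locally uniformly, almost surely. Fix such a realization.

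Let $\psi^\ve$ be the centred Gaussian field with covariance $G$, and let $\vp^\ve=\psi^\ve+\zeta^\ve$. Let $V_L^\ve$ be the lattice version of $V_L$, Wick ordered with $c_\ve$. We use the following two facts from the lattice approximation of $P(\vp)_2$, see \cite{GRS}, \cite[Ch.~VIII]{Si} and \cite[Ch.~8--9]{GJ}.
\begin{enumerate}
\item The variable $V_L^\ve$ and any finitely many variables $\int\vp^\ve f$, $f\in C_c^\infty(\R^2)$, converge jointly in law to their continuum counterparts.
\item The variables $e^{-V_L^\ve}$ are bounded in $L^2$ (Nelson's estimate).
\end{enumerate}
The shift $\zeta^\ve$ only adds Wick monomials of degree less than four with bounded, uniformly convergent coefficients. This affects neither the $L^2$ estimates behind these facts nor the lower bound on the cutoff interaction.

Suppose that $\Psi$ is a continuous function, bounded above and away from zero, of finitely many $\vp(f_i)$ with $f_i\in C_c^\infty(\R^2\setminus\overline{\Lambda_L})$. Let $\nu\in\mathcal M_L$ be the corresponding normalized measure. Let $\nu^\ve$ be the law of $\vp^\ve$ reweighted by $e^{-V_L^\ve}\Psi$. By (1) and (2), $\nu^\ve(F)\to\nu(F)$ for bounded continuous cylinder functions $F$.

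Given the spins outside $Q_L$, the measure $\nu^\ve$ is $\pi_{Q_L}^{\eta,g}$, where $\eta$ is the field on $\partial Q_L$. By (2) and Gaussian tails, the event $\{|\vp|\le R\text{ on }Q_L\cup\partial Q_L\}$ has $\nu^\ve$-probability tending to one. Conditionally on this event, the law in $Q_L$ is a mixture of the measures $\av{\cdot}_{Q_L}^{\eta,g}$. Hence
\[
|\nu(F)-\nu'(F)|\le2\liminf_{\ve\to0}\delta_{r,L}^\ve
\]
for any two such measures $\nu,\nu'$ and any continuous cylinder function $0\le F\le1$ of the field in $\Lambda_r$.

These $\Psi$ are dense in $L^1(e^{-V_L}\mathcal G_\zeta)$ among all admissible ones. These $F$ are dense in $L^1(\nu+\nu')$ among all $\mathcal F_{\Lambda_r}$-measurable functions with values in $[0,1]$. In both cases a fixed countable subfamily suffices. This proves the inequality and the measurability.
\end{proof}

\subsection{Main results}

\begin{theo}\label{theo:main}
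Let $\lambda,\kappa>0$ and $\mu\in\R$. There are $\gamma>0$ and $C$ such that, for every $h\in\R$,
\begin{equation}\label{eq:main}
\E\,d_{r,L}\le Cr(L-r)^{-\gamma},\qquad L\ge r+5 .
\end{equation}
For every $h\in\R$, almost surely, \eqref{eq:model} has exactly one Gibbs measure $\nu_{h,\xi}$. Every sequence $\nu_L\in\mathcal M_L$ converges to it in total variation on bounded sets.
\end{theo}

\begin{proof}
By Lemma \ref{lem:verify}, Theorem \ref{theo:power} applies. Proposition \ref{prop:limit} and Fatou's lemma give \eqref{eq:main}. Since $d_{r,L}$ decreases in $L$, almost surely $d_{r,L}\to0$ for every $r$. Two Gibbs measures are at distance at most $d_{r,L}$ on $\Lambda_r$ for all $L>r$, so they coincide.

The sets $\mathcal M_L$ are nonempty and nested. Any sequence $\nu_n\in\mathcal M_n$ is therefore Cauchy in total variation on each $\Lambda_r$. The limits are consistent and define, by Minlos' theorem, a probability measure $\nu$ on $\mathcal D'(\R^2)$.

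It remains to show that $\nu$ is a Gibbs measure. Fix $L$, and write $\nu_n=e^{-V_L}\Psi_n\,d\mathcal G_\zeta$ for $n\ge L$. On $\mathcal F_{\Lambda_{L+1}}$ this measure has density $e^{-V_L}\widetilde\Psi_n$, where $\widetilde\Psi_n$ is the conditional expectation of $\Psi_n$ given $\mathcal F_{\Lambda_{L+1}}$. By the Markov property of the free field, $\widetilde\Psi_n$ is again measurable with respect to the field outside $\overline{\Lambda_L}$. The densities converge in $L^1(\mathcal G_\zeta)$, hence almost everywhere along a subsequence. Their limit thus has the form required in Definition \ref{def:gibbs}.
\end{proof}

\begin{theo}\label{theo:mainexp}
Let $\lambda,\kappa>0$ and $\mu\in\R$. There is a closed set $E\subset\R$ of Lebesgue measure zero such that, for each $h\notin E$ and some $c>0$ depending on $h$,
\[
\E\,d_{1,L}\le6e^{-cL}\qquad\text{for all }L\ge2 .
\]
There is $\kappa_0=\kappa_0(\lambda,\mu)$ such that $E$ is empty for $\kappa\ge\kappa_0$.
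\end{theo}

\begin{proof}
Put $\underline m_h(\ell)=\liminf_{\ve\to0}m_h^\ve(\ell)$ and
\[
E=\big\{h\in\R:\ \ell\,\underline m_h(\ell)\ge c_*\sqrt{\log\ell}\ \text{ for all }\ell\ge6\big\}.
\]
If $h\notin E$, the hypothesis of Theorem \ref{theo:exp} holds for one fixed $\ell$ along a sequence $\ve\to0$. Proposition \ref{prop:limit} and Fatou's lemma then give the exponential bound.

By \eqref{eq:average}, Fatou's lemma and Markov's inequality, the part of $E$ in any interval of length two has measure at most $C/(c_*\sqrt{\log\ell})$ for every $\ell\ge6$. So $E$ is a null set. By \eqref{eq:strong} it is empty for large $\kappa$.

Up to an error $\ve$, the number $m_h^\ve(\ell)$ is the mean of $\min(W_0^\ell,B)$. This is a bounded function of the disorder in a square of side at most $3\ell$. The Cameron--Martin formula gives $|\underline m_h(\ell)-\underline m_{h'}(\ell)|\le CB\ell|h-h'|/\kappa$. Hence $E$ is closed.
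\end{proof}

The disorder also restores the symmetry and removes the discontinuity in $h$ that the pure model has at low temperature.

\begin{cor}
Let $\bar\nu_h=\E\nu_{h,\xi}$, and let $\gamma$ be as in Theorem \ref{theo:main}.
\begin{enumerate}
\item The measure $\bar\nu_h$ is Euclidean invariant, and $\bar\nu_0$ is invariant under $\vp\mapsto-\vp$.
\item We have $\|\bar\nu_{h+s}-\bar\nu_h\|_{\Lambda_1}\le C|s|^{\gamma/(1+\gamma)}$ for all $h,s\in\R$.
\item Let $F,F'$ take values in $[0,1]$. Suppose that $F$ depends on the field in $\Lambda_1$, and $F'$ on the field in a bounded open set disjoint from $\overline{\Lambda_L}$. Then
\[
\big|\nu_{h,\xi}(FF')-\nu_{h,\xi}(F)\nu_{h,\xi}(F')\big|\le d_{1,L}.
\]
\end{enumerate}
\end{cor}

\begin{proof}
A Euclidean motion maps a Gibbs measure to a Gibbs measure for the transformed noise, because the image of a large square contains any given square. For $h=0$ the change of sign does the same. Thus (1) follows from uniqueness.

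For (2), consider the element of $\mathcal M_L$ with constant $\Psi$. Its restriction to $\Lambda_1$ depends only on $\zeta|_{\Lambda_L}$, and it is within $d_{1,L}$ of the Gibbs measure. Choose $k\in C_c^\infty(\R^2)$ with $k=1$ on $\Lambda_L$ and $\|(1-\Delta)k\|_{L^2}\le CL$. Replacing $h$ by $h+s$ has the same effect on $\zeta|_{\Lambda_L}$ as shifting $\xi$ by $s\kappa^{-1}(1-\Delta)k$. Therefore
\[
\|\bar\nu_{h+s}-\bar\nu_h\|_{\Lambda_1}\le CL^{-\gamma}+CL|s|,
\]
and we optimize in $L$.

For (3), the Gibbs measure agrees with an element of $\mathcal M_L$ on a square that contains both sets. Reweighting this element by $F'$ gives another element of $\mathcal M_L$, unless $F'$ has mean zero, in which case there is nothing to prove.
\end{proof}

\begin{rem}
The choices in the proof of Theorem \ref{theo:power} give $\gamma\ge ce^{-C/\kappa^2}$, with $c,C$ depending only on $\lambda$ and $\mu$. The proofs of exponential decay in \cite{DX,AHP} use the fact that two ordered Ising configurations which disagree along a circuit induce extremal boundary conditions inside it. This fails for continuous spins, and we do not know whether $E$ is empty for all $\kappa>0$.
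\end{rem}

\appendix
\section{Proof of Proposition \ref{prop:apriori}}\label{app}

The inequality $u\ge0$ follows from monotonicity and symmetry. Below, $\|\cdot\|_p$ is the $L^p$ norm with weight $\ve^2$ on sites or edges, and $\nabla f=(f_x-f_y)/\ve$ on an edge $\{x,y\}$.

\emph{Step 1: the equation.} Let $(\beta_x)_{x\in Q}$ be independent Brownian motions, and consider
\begin{align*}
d\vp&=(\Delta\vp-U'(\vp)+1)\,dt+\sqrt2\,\ve^{-1}d\beta&&\text{in }D,\\
dX&=(\Delta X-X)\,dt+\sqrt2\,\ve^{-1}d\beta&&\text{in }Q.
\end{align*}
Here $\vp=R$ on $Q\setminus D$, and both fields vanish outside $Q$. The invariant laws are $\pi_D^{\theta,1}$ and the Dirichlet free field in $Q$, whose covariance we denote by $G_Q$. If we start from their product, both marginals are stationary. The Krylov--Bogoliubov argument then gives a jointly stationary solution with these marginals. We write $\mathbf E$ for its expectation.

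The field $v=\vp-X$ has all moments, and $\mathbf Ev_x^2\le CR^2$ by Lemma \ref{lem:trunc}. We have $u=\mathbf Ev$ in $D$, and we use this formula to define $u$ elsewhere. In $D$,
\begin{equation}\label{eq:v}
\partial_tv=\Delta v-\lambda v^3+Y_0+Y_1v+Y_2v^2,
\end{equation}
where
\[
Y_0=1-\mu X-\lambda(X^3-3c_\ve X),\qquad Y_1=-1-\mu-3\lambda(X^2-c_\ve),\qquad Y_2=-3\lambda X .
\]
We set $Y_j=0$ outside $Q$.

\emph{Step 2: the Gaussian terms.} For $1\ge2^{-i}\ge\ve$, let $P_i$ be the averaging operator over the dyadic squares of side $2^{-i}$ in $z+[-2,2)^2$. Put
\[
\mathcal Y=\max_{j}\max_i2^{-i/2}\|P_iY_j\|_\infty .
\]
By the maximum principle and \eqref{eq:green}, we have $0\le G_Q(x,y)\le G(x-y)$ and
\[
0\le c_\ve-G_Q(x,x)\le\max_{y\in\partial Q}G(x-y)\le C\log\big(2+1/\dist(x,\partial Q)\big).
\]
Expand $Y_j$ in Wick powers with respect to $G_Q$. The two bounds show that each value of $P_iY_j$ has second moment at most $C(1+i)^3$. Gaussian hypercontractivity gives
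\begin{equation}\label{eq:Y}
\mathbf E\mathcal Y^8\le C\sum_{i\ge0}4^i\,2^{-4i}(1+i)^{12}\le C .
\end{equation}

Let $\phi$ be supported in $z+Q_2$. The $L^1$ Poincar\'e inequality on squares gives
\[
\|(P_i-P_{i-1})\phi\|_1\le C\min\big(\|\phi\|_1,\,2^{-i}\|\nabla\phi\|_1\big).
\]
Since $\int Y_j\phi=\int(P_0Y_j)(P_0\phi)+\sum_{i\ge1}\int(P_iY_j)(P_i-P_{i-1})\phi$, we obtain
\begin{equation}\label{eq:dual}
\Big|\int Y_j\phi\Big|\le C\mathcal Y\big(\|\phi\|_1+\|\phi\|_1^{1/2}\|\nabla\phi\|_1^{1/2}\big).
\end{equation}

\emph{Step 3: a weighted energy estimate.} Define
\[
\rho_x=(2-|x-z|_\infty)_+^2,\qquad f=\rho v,\qquad F=\rho^2v,\qquad N=1+\|\nabla F\|_2^2+\|f\|_4^4 .
\]
Then $\rho\le4$ and $|\nabla\rho|\le4$, and \eqref{eq:v} holds at every site of $Q$ where $\rho>0$. We call an edge $\{x,y\}$ \emph{inner} if $\rho_x,\rho_y>0$, and in that case $\frac14\le\rho_x/\rho_y\le4$. We call it a \emph{rim} edge if $\rho_x>0=\rho_y$, and in that case $\rho_x=\ve^2$. There are at most $C/\ve$ rim edges. On an edge put $\bar f=|f_x|+|f_y|$.

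For $1\le k\le3$ and on every edge,
\[
|\nabla(\rho^4v^k)|\le C(1+\bar f^2)|\nabla F|+C(1+\bar f^3).
\]
On an inner edge this is the mean value theorem for $\rho^{4-2k}F^k$ as a function of $(\rho,F)$. On a rim edge the left side equals $\rho_x^{3-k}|f_x|^{k-1}|\nabla F|$. By H\"older's inequality,
\[
\|\rho^4v^k\|_1\le CN^{3/4},\qquad\|\nabla(\rho^4v^k)\|_1\le CN .
\]
These bounds are trivial for $k=0$. Thus \eqref{eq:dual} yields
\begin{equation}\label{eq:pair}
\Big|\int Y_j\rho^4v^k\Big|\le C\mathcal YN^{7/8},\qquad0\le j\le2,\quad0\le k\le3 .
\end{equation}

Summation by parts gives the identity
\[
\int\rho^4v\,\Delta v=-\|\nabla F\|_2^2+\sum_{\{x,y\}}(\rho_x^2-\rho_y^2)^2v_xv_y .
\]
On inner edges $(\rho_x^2-\rho_y^2)^2\le C\ve^2\rho_x\rho_y$, so they contribute at most $C\|f\|_2^2\le CN^{1/2}$ to the sum. The rim edges contribute at most $C\ve^{-1}\ve^8R^2\le C$ in expectation. We multiply \eqref{eq:v} by $\rho^4v$, sum over sites, and use stationarity and \eqref{eq:pair}. This gives
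\[
\mathbf EN\le C+C\,\mathbf EN^{1/2}+C\,\mathbf E\big[\mathcal YN^{7/8}\big].
\]
Since $\mathbf EN<\infty$, Young's inequality and \eqref{eq:Y} imply $\mathbf EN\le C$. As $\rho\ge1$ on $z+Q_1$,
\[
\int_{(z+Q_1)\cap Q}u\le C\,\mathbf E\|f\|_4\le C .
\]

\emph{Step 4: the flux.} Multiply \eqref{eq:v} by $\rho^4$, sum over $Q$ and take expectations. By stationarity, \eqref{eq:pair} and Step 3, we get $|\int_Q\rho^4\Delta u|\le C$. Since $u=0$ on $\partial Q$,
\[
\sum_{x\in\partial Q}\rho_{x'}^4u_{x'}=-\int_Q\rho^4\Delta u-\mathbf E\sum_{\{x,y\}\subset Q}(\rho_x^4-\rho_y^4)(v_x-v_y).
\]
On an inner edge we use $\rho_x^2(v_x-v_y)=F_x-F_y-(\rho_x^2-\rho_y^2)v_y$ to obtain
\[
|\rho_x^4-\rho_y^4|\,|v_x-v_y|\le C\ve^2\big(|\nabla F|+\bar f\big).
\]
These terms sum to at most $CN$. The rim edges contribute at most $C\ve^{7}R$ in expectation. Hence $\sum_{x\in\partial Q}\rho_{x'}^4u_{x'}\le C$. Every term of this sum is nonnegative and $\rho\ge1$ on $z+Q_1$, which completes the proof. \qed

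\end{document}
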